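# Logarithmic Approximation for Near Neighbor Search in Every Norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every norm on $\mathbb R^d$, given by an evaluation oracle, and every fixed $\varepsilon>0$, we construct an $O(\log d)$-approximate near neighbor data structure. Its space and preprocessing time are $n^{1+\varepsilon}\mathrm{poly}(d)$, and its query time is $\mathrm{poly}(d,\log n)$. The best previous time-efficient approximation was $\exp(\tilde O(\sqrt{\log d}))$, with exponential preprocessing. We also show that $\log d$ is the right order for polynomial-size decision trees, already for the operator norm on matrices. The main tool is a terminal embedding for general norms, evaluated on a query by convex programming.

## 1. Introduction

In the $c$-approximate near neighbor problem ($c$-ANN), we preprocess a set $P$ of $n$ points in $(\mathbb R^d,\|\cdot\|)$ and a radius $r>0$. Given a query $q$ within distance $r$ of $P$, we must return a point of $P$ within distance $cr$ of $q$. Which approximation can be achieved efficiently for an arbitrary norm? This question is raised in [ANN+17, Problem 2], which also asks for stronger hardness results for general norms.

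### Previous results

The table lists the bounds for general norms. Here $\varepsilon$ is a constant, and resource bounds omit $\mathrm{poly}(d,\log n)$ factors.

| Source | Approximation | Space | Query | Preprocessing |
|---|---|---|---|---|
| John's theorem and Euclidean ANN | $O(\sqrt d)$ | $n^{1+\varepsilon}$ | $n^\varepsilon$ | $n^{1+\varepsilon}$ |
| [ANN+18a], cell-probe model only | $O(\varepsilon^{-2}\log d)$ | $n^{1+\varepsilon}$ | $n^\varepsilon$ probes, unrestricted time | unrestricted |
| [ANN+18b] | $\exp(\tilde O(\sqrt{\log d}))$ | $n^{1+\varepsilon}$ | $n^\varepsilon$ | exponential in $d$ |
| [ANN+18b] | $\exp(\tilde O(\log^{2/3}d))$ | $n^{O(1)}$ | $1$ | $n^{O(1)}$ |
| **This paper** | $O(\varepsilon^{-1}\log d)$ | $n^{1+\varepsilon}$ | $1$ | $n^{1+\varepsilon}$ |

Krauthgamer and Petruschka [KP26] recently reduced the space in the fourth row, without improving its approximation. Kush, Nikolov and Tang [KNT21] reduce ANN to efficiently computable average-distortion embeddings. However, Naor's embedding for general norms [Nao21] comes from duality and is not algorithmic. For the operator norm, [KNT21] achieve approximation $O(\log d)$, with exponential preprocessing and query time $n^\varepsilon$.

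The strongest previous decision-tree lower bound that we know of, for any norm, is approximation $\Omega(\log\log d)$ [ACP08, KP12]. It holds for $\ell_\infty$, where it matches Indyk's algorithm [Ind01].

### New results

Throughout, $n,d\ge2$. The machine model is specified in Section 2.

**Theorem 1.** Every norm on $\mathbb R^d$ admits the following $c$-ANN data structures.

* **(a)** For $\varepsilon\in(0,1]$: approximation $c=O(\varepsilon^{-1}\log d)$, space and preprocessing time $C_\varepsilon n^{1+\varepsilon}\mathrm{poly}(d,\log n)$, and query time $C_\varepsilon\,\mathrm{poly}(d,\log n)$. Here $C_\varepsilon=(2/\varepsilon)^{O(1/\varepsilon)}$.
* **(b)** For $19\le c\le d$: space and preprocessing time $n^{O(d^{O(1/c)})}\mathrm{poly}(d)$, and query time $\mathrm{poly}(d,\log n)$.

The query algorithms are deterministic. With probability at least $1-1/n$ over preprocessing, they are correct on all queries simultaneously.

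For lower bounds we use the standard asymmetric communication problem. Alice holds $q$ and Bob holds $P$. Using public coins, and with error at most $1/3$, they must distinguish $\min_{x\in P}\|q-x\|\le r$ from $\min_{x\in P}\|q-x\|>cr$. Alice sends at most $a$ bits in total, and Bob at most $b$.

**Theorem 2.**

* **(a)** For every norm on $\mathbb R^d$ and $19\le c\le d$, there is a protocol with $a=O(d^{O(1/c)}\log n)$ and $b=\mathrm{poly}(d,\log n)$.
* **(b)** Fix $\alpha\in(0,1)$. Let $n$ be sufficiently large, $D\ge(\log_2n)^{10}$, and $1\le c\le(\log_2D)/600$. For the operator norm on $D\times D$ matrices, every protocol has
$$a\ge\alpha D^{1/(160c)}\log_2n\qquad\text{or}\qquad b\ge n^{1-\alpha}.$$

Thus the exponent $d^{\Theta(1/c)}$ is tight in this model. In particular, polynomial-size decision trees for the operator norm need $c=\Omega(\log d)$ (Corollary 9). As with the $\ell_\infty$ bounds, we do not claim a lower bound for unrestricted data structures.

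### The idea

Our construction resembles the approach to Euclidean terminal embeddings of Cherapanamjeri and Nelson [CN24], which builds on [MMMR18, NN19]. An embedding only has to control inner products between a query and the data points, called *terminals*. The query's image can then be defined by a convex program, which the ellipsoid method solves without scanning the terminals. Like them, we use an extra normalizing coordinate, and we borrow their net argument for adaptive queries.

Their oracle for the convex program is itself a near neighbor structure, which would be circular here. We find a program that needs only the oracle for the norm.

Let $\Phi(t)$ be the least Euclidean variance obtainable by moving each terminal a distance at most $t$ in the given norm. After a standard reduction, $\Phi(0)\le\mathrm{poly}(d)$. Also $\Phi(2k)\ge1$, unless half the terminals lie in a ball of radius $O(k)$. Hence
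$$\Phi(t+2)\ge d^{-O(1/k)}\Phi(t)$$
for some $t$. Now project the query, in the Euclidean sense, onto a norm ball of the intermediate radius $t+1$. The optimality condition for this one projection gives an inner product bound against every nearby terminal.

## 2. Conventions

Write $|\cdot|$ for the Euclidean norm and $K$ for the unit ball of $\|\cdot\|$. We use a real RAM with floor, elementary functions, uniform and Gaussian samples, and unit-cost evaluation of $\|\cdot\|$. We need two consequences of the ellipsoid method [GLS88, §§4.3–4.6].

1. One can compute coordinates in which
$$|x|/\Delta\le\|x\|\le|x|,\qquad\Delta:=d^3.$$
This is done once per norm. It takes time polynomial in $d$ and in the logarithms of given inner and outer radii of $K$. We assume such coordinates.
2. Suppose a convex body has a membership oracle and known inner and outer balls. A convex function with an approximate evaluation oracle can be minimized over it to additive error $\delta$. The time is polynomial in $d$, $\log(1/\delta)$, and the logarithms of the magnitudes involved.

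In particular, we can compute a point of $y+tK$ within Euclidean distance $\delta$ of the shortest vector of that set. A slight shrinking towards $y$ ensures exact feasibility. Put
$$H_t(y)=\min\{|e|:e\in y+tK\},\qquad \Lambda=d^7,\qquad\Omega=\{x:|x|\le\Lambda\}.$$
In Sections 3 and 4, $k\ge1$ is an integer and
$$\gamma_0=\Lambda^{-2/k}=d^{-14/k},\qquad\gamma=d^{-15/k},\qquad M=2(\Lambda+2k\Delta).$$

## 3. A terminal embedding for any norm

The first lemma finds either a heavy cluster or a useful radius. Dichotomies of this kind appear in [Ind01, ANN+18a].

**Lemma 3.** Let $\mu$ be a distribution on a finite set $P\subset\Omega$, and let $\delta\in(0,1)$. In time $|P|\,\mathrm{poly}(d,k,\log(1/\delta))$ one can find one of the following.

* **(A)** A set $C\subseteq P$ with $\mu(C)\ge1/2$ and $\|\cdot\|$-diameter at most $4k+4$.
* **(B)** An integer $t\in[0,2k]$, a point $z$, and vectors $r_x\in x-z+tK$, with $|z|,|r_x|\le M$, such that for $x\sim\mu$,
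$$\mathbb E r_x=0,\qquad\mathbb E|r_x|^2\ge2,\qquad\mathbb E H_{t+2}(x-z)^2\ge\gamma_0\,\mathbb E|r_x|^2-\delta.$$

*Proof.* Let $\Phi(t)=\min_z\mathbb E H_t(x-z)^2$. The objective is convex in $z$. It is at most $\Lambda^2$ at $z=0$, and it exceeds $\Lambda^2$ when $|z|>2\Lambda+t\Delta$. Evaluating it takes $|P|$ projections. So for each $t=2i$, $0\le i\le k$, we can compute $z'$ and points $y_x\in tK$ with
$$\mathbb E|x+y_x-z'|^2\le\Phi(t)+\delta.$$
Set $z=\mathbb E(x+y_x)$, $r_x=x+y_x-z$ and $V_i=\mathbb E|r_x|^2$. Then $\mathbb Er_x=0$ and $|z|,|r_x|\le M$. Since the mean minimizes expected squared distance,
$$\Phi(2i)\le V_i\le\Phi(2i)+\delta,\qquad V_0\le\Lambda^2.$$

Suppose some $V_i\le2$. By Markov's inequality, $C=\{x:|r_x|\le2\}$ has measure at least $1/2$. Its points satisfy $\|x-z\|\le2k+2$, which gives (A).

Otherwise $V_k/V_0\ge\Lambda^{-2}$, so $V_{i+1}\ge\gamma_0V_i$ for some $i<k$. The solution for $t=2i$ then satisfies
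$$\mathbb E H_{t+2}(x-z)^2\ge\Phi(t+2)\ge V_{i+1}-\delta\ge\gamma_0V_i-\delta,$$
which gives (B). ∎

Given $(z,t)$ from (B), a query $q$ solves the convex program
$$e^*=\operatorname{argmin}\{|e|:e\in q-z+(t+1)K\}.\tag{1}$$
If $\|q-x\|\le1$, then
$$x-z+tK\ \subseteq\ q-z+(t+1)K\ \subseteq\ x-z+(t+2)K.$$
The first inclusion makes $r_x$ feasible for (1). Hence $|e^*|\le|r_x|$, and $\langle r_x-e^*,e^*\rangle\ge0$ by first-order optimality. The second inclusion gives $|e^*|\ge H_{t+2}(x-z)$. Therefore
$$|e^*|\le|r_x|,\qquad\langle r_x,e^*\rangle\ge|e^*|^2\ge H_{t+2}(x-z)^2.\tag{2}$$

The lengths $|r_x|$ may be very uneven. We even them out by concatenating several stages.

**Theorem 4 (terminal embedding).** Let $w$ be a positive probability vector on a finite set $P\subset\Omega$. In time $|P|\,\mathrm{poly}(d,k)$ one can compute vectors $u_x\in\mathbb R^m$ and numbers $\sigma_x\in[-1,1]$ for $x\in P$, a list $Q\subseteq P$, and a map $v$ from $\Omega$ to the unit sphere of $\mathbb R^m$, such that:

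1. $|u_x|\le1$ for all $x$, and $\sum_xw(x)u_x=0$.
2. $\sum_xw(x)\sigma_x\ge\gamma$.
3. If $q\in\Omega$ satisfies $\|q-y\|>4k+5$ for all $y\in Q$, then $\langle u_x,v(q)\rangle\ge\sigma_x$ for every $x\in P$ with $\|q-x\|\le1$.

The dimension $m$, the size of $Q$, and the description size and evaluation time of $v$ are all $\mathrm{poly}(d,k)$.

*Proof.* Put
$$\eta=\frac1{8k},\qquad N=\frac{M+1}{\eta\gamma_0},\qquad h=N-M-1\ge(1-\eta)N,\qquad\delta=\frac\eta{N^2}.$$

*The stages.* Initially every $x$ is *active* and has an empty vector $U_x$. While the active points have total weight more than $\eta$, apply Lemma 3 to $w$ conditioned on them.

* In case (A), add one point of $C$ to $Q$. Deactivate all points of $C$ and call them *covered*.
* In case (B), record $(z,t)$. Append $r_x$ to $U_x$ for each active $x$, and append a zero block for every other $x$. Then deactivate the points with $|U_x|\ge h$.

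We always have $|U_x|\le h+M=N-1$. Case (A) at least halves the active weight, so it occurs at most $\lceil\log_2(1/\eta)\rceil$ times. Case (B) increases $\sum w(x)|U_x|^2$ by at least $2\eta$, so it occurs $J\le N^2/(2\eta)$ times. In particular, $2\delta J\le1$ and $\delta\sqrt J\le1$.

Denote the outputs of the $j$th stage of type (B) by $z_j,t_j,r_{j,x}$, with $r_{j,x}=0$ for inactive $x$.

*The terminals.* Set $u_x=(U_x/N,0)\in\mathbb R^{dJ+1}$. Each block has $w$-mean zero, so property 1 holds.

If $x$ is active in stage $j$, compute a number $a_j(x)\ge0$ with
$$H_{t_j+2}(x-z_j)^2-\delta\le a_j(x)\le H_{t_j+2}(x-z_j)^2.$$
Otherwise put $a_j(x)=0$. In both cases $a_j(x)\le|r_{j,x}|^2$. Define
$$\sigma'_x=\frac1{N^2}\sum_ja_j(x)-\frac1N\ \in\ [-1,|u_x|^2].$$
Let $\sigma_x=1$ if $x$ is covered, and $\sigma_x=\sigma'_x$ otherwise.

Lemma 3 gives $\sum_xw(x)a_j(x)\ge\gamma_0\sum_xw(x)|r_{j,x}|^2-2\delta$. Summing over $j$ and using $2/N\le\eta\gamma_0$, we get
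$$\sum_xw(x)\sigma'_x\ge\gamma_0\Big(\sum_xw(x)|u_x|^2-\eta\Big).$$
For covered $x$ we have $\sigma_x-\sigma'_x\ge\gamma_0(1-|u_x|^2)$. Every other inactive point has $|u_x|\ge1-\eta$. The inactive points have total weight at least $1-\eta$. Hence
$$\sum_xw(x)\sigma_x\ge\gamma_0\big((1-\eta)^3-\eta\big)\ge\gamma_0\Big(1-\frac1{2k}\Big)\ge\gamma_02^{-1/k}\ge\gamma.$$
This is property 2.

*The query.* For each $j$, compute $e_j$ within distance $\delta$ of the solution $e_j^*$ of (1) for $(z_j,t_j)$. Keep the longest prefix of the blocks $(e_1,\dots,e_J)$ whose Euclidean length is at most $N$, and replace the other blocks by zero. Divide by $N$, and append one nonnegative coordinate that makes the length $1$. This is $v(q)$.

Let $q,x$ be as in property 3. Then $x$ is not covered, since otherwise $q$ would be within $4k+5$ of $Q$. The stages in which $x$ is active form a prefix $1,\dots,j_0$. By (2),
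$$|(e_1,\dots,e_{j_0})|\le|U_x|+\delta\sqrt J\le N,$$
so the query keeps all these blocks. The later blocks of $U_x$ vanish. By (2) and Cauchy–Schwarz,
$$N^2\langle u_x,v(q)\rangle=\sum_{j\le j_0}\langle r_{j,x},e_j\rangle\ge\sum_ja_j(x)-|U_x|\,\delta\sqrt J\ge N^2\sigma_x.$$
Finally, $N$, $J$ and $1/\delta$ are $\mathrm{poly}(d,k)$, which gives the resource bounds. ∎

## 4. The data structure

We build a tree whose nodes carry weights on the data points. The query descends so that the weight of its near neighbor grows. The construction combines multiplicative weights with Gaussian filters in the spirit of [ALRW17].

### 4.1 One round

A query *hits* a list if it is within distance $4k+5$ of a point on the list.

A *round* starts from a positive probability vector $w$ on $P\subset\Omega$. It randomly produces some lists, $B$ children that each carry a new probability vector, and a rule by which a query chooses a child. The round has *exponent* $p\ge1$ if, for all $q\in\Omega$ and $x\in P$ with $\|q-x\|\le1$,
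$$\mathbb E\Big[\mathbf 1\{q\text{ hits no list}\}\,\frac{w(x)}{w'(x)}\Big]\le B^{-1/p},\tag{3}$$
where $w'$ is the vector of the chosen child.

Both of our rounds apply Theorem 4 to $w$ and then make an update of the form
$$w'(y)\ \propto\ w(y)\exp\big(s\langle u_y,g\rangle-s'\sigma_y\big).\tag{4}$$
The second term compensates the points whose guarantee $\sigma_y$ is weak. For this update,
$$\frac{w(x)}{w'(x)}=\mathbb E_{y\sim w}\exp\big(s\langle u_y-u_x,g\rangle+s'(\sigma_x-\sigma_y)\big).\tag{5}$$

**Lemma 5.** There is a round with $B=2$ and exponent $O(\gamma^{-2})$ that uses one embedding.

*Proof.* Let $\omega=\sqrt{2/\pi}$ and $s'=\omega s$, with $s$ chosen below. Draw a standard Gaussian vector $g_0$. The two children apply (4) with $g=g_0$ and $g=-g_0$. The query chooses the sign for which $\langle v(q),g\rangle\ge0$. The chosen vector therefore satisfies $\mathbb Eg=\omega v(q)$.

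The list does not depend on $g_0$, so assume that $q$ does not hit it. For an independent $y\sim w$, put
$$\zeta=\langle u_y-u_x,g\rangle+\omega(\sigma_x-\sigma_y).$$
Theorem 4 gives $\mathbb E\zeta\le-\omega\gamma$. Also $|\zeta|\le|\langle u_y-u_x,g_0\rangle|+2$, and given $y$ this inner product is a centered Gaussian of variance at most $4$. Thus $\mathbb E[\zeta^2e^{|\zeta|}]\le C_0$ for an absolute constant $C_0\ge1$.

For $0\le s\le1$, the expectation of (5) is
$$\mathbb Ee^{s\zeta}\le1-s\omega\gamma+C_0s^2.$$
Taking $s=\omega\gamma/(2C_0)$ proves (3) with $p=4C_0/(\omega\gamma)^2$. ∎

**Lemma 6.** Let $\varepsilon\in(0,1]$ and suppose $\gamma\ge1-\varepsilon/16$. There is a round with exponent $1+\varepsilon$ that uses $(2/\varepsilon)^{O(1/\varepsilon)}$ children and embeddings.

*Proof.* Let $\varphi$ and $F$ be the standard normal density and distribution function. Choose $\tau\ge1$ with
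$$1+\ln(8\tau)\le\varepsilon\tau^2/16,\qquad\tau^2=O(\varepsilon^{-1}\log(2/\varepsilon)).$$
Set
$$B=1+\lceil2\tau/\varphi(\tau)\rceil\le8\tau e^{\tau^2/2},\qquad L=\lceil13\tau^4\rceil,\qquad s=\tau/\sqrt L,\qquad s'=2s^2.$$

Generate each child independently from $w$ by $L$ steps. Step $l$ applies Theorem 4 to the current weights, obtaining a map $v_l$ and a list. It then applies (4) with a fresh standard Gaussian vector $g_l$. The query chooses the child with the largest *score*
$$\xi=L^{-1/2}\sum_{l\le L}\langle v_l(q),g_l\rangle.$$
Each $v_l(q)$ is a unit vector determined before $g_l$ is drawn. So the $B$ scores are independent standard normal variables.

Consider one step of one child. Condition on the past, suppose that $q$ does not hit this step's list, and write $v=v_l(q)$. By (5),
$$\mathbb E_g\Big[e^{2s\langle v,g\rangle}\frac{w(x)}{w'(x)}\Big]=\mathbb E_y\exp\Big(\frac{s^2}2|2v-u_x+u_y|^2+2s^2(\sigma_x-\sigma_y)\Big).$$
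Since $|2v-u_x|^2\le5-4\sigma_x$, the exponent is at most $s^2(3+\zeta)$, where
$$\zeta=\langle2v-u_x,u_y\rangle-2\sigma_y\in[-5,5],\qquad\mathbb E_y\zeta\le-2\gamma.$$
By Hoeffding's lemma, the expectation is at most $\exp((3-2\gamma)s^2+13s^4)$.

For a fixed child, let $Y$ be the initial weight of $x$ divided by its final weight, with $Y=0$ if $q$ hits one of this child's lists. Iterating the one-step bound gives
$$\mathbb E[Ye^{2\tau\xi}]\le\exp((3-2\gamma)\tau^2+1).\tag{6}$$

We claim that $F(t)^{B-1}\le e^{2\tau(t-\tau)}$ for all real $t$. This is clear for $t\ge\tau$. For $t<\tau$, concavity of $\ln F$ gives $\ln F(t)\le\varphi(\tau)(t-\tau)$, and $(B-1)\varphi(\tau)\ge2\tau$.

By independence of the children, the claim and (6), the left side of (3) is at most
$$B\,\mathbb E[YF(\xi)^{B-1}]\le B\exp((1-2\gamma)\tau^2+1)\le\exp\Big(-\Big(\frac12-\frac{3\varepsilon}{16}\Big)\tau^2\Big).$$
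Finally, $\ln B\le(\frac12+\frac\varepsilon{16})\tau^2$ and $(1+\varepsilon/8)/(1-3\varepsilon/8)\le1+\varepsilon$. ∎

### 4.2 Proof of Theorem 1

Fix a type of round, with exponent $p$. We first build a structure for one fixed query $q$ that has a point $x\in P$ with $\|q-x\|\le1$.

**Bounding the diameter.** Partition $\mathbb R^d$ by a randomly shifted cubic grid of side $10d\Delta$, and store the nonempty cells in sorted order. The $\ell_1$ distance between $q$ and $x$ is at most $\sqrt d\,\Delta$. So the grid separates them with probability at most $1/10$. Each cell has Euclidean radius $5d^{4.5}\le\Lambda$, so it lies in $\Omega$ once its center is moved to the origin.

**The tree.** Consider a cell with $n'$ data points. The root has uniform weights on them. Every nonempty node runs an independent round. In each resulting child, at depth $j$, delete the points of weight less than $B^{j/p}/(10n')$ and renormalize the rest. Empty nodes are leaves.

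The query follows its chosen children and checks every list it meets. On a hit, it returns the point that was hit.

**Cost.** A node at depth $j$ has at most $10n'B^{-j/p}$ points. So nonempty nodes satisfy $B^j\le(10n')^p$, and the depth is $O(p\log n)$. The sizes of the point sets at any one depth sum to at most
$$B^j\cdot10n'B^{-j/p}\le(10n')^p.$$
Summing over cells gives at most $(10n)^p$ per depth. If a round uses $E$ embeddings, space and preprocessing time are at most $(10n)^p\,Ep\log n\cdot\mathrm{poly}(d,k)$. The query time is at most $Ep\log n\cdot\mathrm{poly}(d,k)$.

**Correctness.** Suppose $q$ and $x$ share a cell. Let $w_j(x)$ be the weight of $x$ at depth $j$ of the query's path, before deletion. Put
$$X_j=\frac{B^{j/p}}{n'w_j(x)}.$$
Set $X_j=0$ once a hit has occurred, and stop the process as soon as it exceeds $10$. In the absence of a hit, this happens exactly when $x$ is deleted.

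Renormalization only increases the weight of a surviving point. So by (3), $X_j$ is a nonnegative supermartingale with $X_0=1$. If there is no hit, the path ends at an empty node, so some $X_j$ exceeds $10$. By the maximal inequality, this has probability at most $1/10$.

Altogether, with probability at least $4/5$ the structure returns a point within distance $4k+5$ of $q$. It never returns a farther point.

**All queries at once.** Rescale so that $r=1/2$, and round each query to the lattice $d^{-1}\mathbb Z^d$. This moves it by at most $1/2$ in $\|\cdot\|$. At most $n(2d\Delta+1)^d$ lattice points lie within distance $1$ of $P$.

Build $O(d\log d+\log n)$ independent copies of the structure. By a union bound, with probability at least $1-1/n$ every such lattice point is answered by some copy. The answer is within $4k+5.5=(8k+11)r$ of the original query.

For (a), take $k=\lceil240\varepsilon^{-1}\ln d\rceil$. Then $\gamma\ge1-\varepsilon/16$, and Lemma 6 applies.

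For (b), take $k=\lfloor(c-11)/8\rfloor\ge c/27$ and use Lemma 5, which gives $p=O(d^{30/k})$. ∎

### 4.3 Proof of Theorem 2(a)

Rescale to $r=1$ and take $k$ as in Theorem 1(b). The players simulate one copy of the structure built from Lemma 5. The grid shift and the Gaussians are public.

Alice sends an $O(\log n)$-bit public hash of her cell. Except with probability $1/100$, Bob identifies the cell or learns that it is empty.

In each round Bob sends the list and the pairs $(z_j,t_j)$, relative to the cell's center and rounded to $O(\log d)$ bits per coordinate. The solution of (1) is $1$-Lipschitz in $z$, so rounding $z_j$ is absorbed by the tolerance $\delta$ in Theorem 4. List points move by at most $1$.

Alice answers "near" if a rounded list point is within $4k+6$ of $q$. This is sound because $4k+7\le c$. Otherwise she sends her choice of sign. Bob answers "far" when his point set is empty.

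There are $O(d^{30/k}\log n)$ rounds, and the error probability is at most $0.21$. ∎

## 5. The lower bound

Notation in this section is independent of Sections 3 and 4, and $\|\cdot\|$ is the operator norm.

We follow the expansion approach to lower bounds [ACP08, PTW10]. The new ingredient is a hard distribution built from two interlaced chains of random subspaces. The use of hypercontractivity for random subspaces is in the spirit of [KR11].

Under the hypotheses of Theorem 2(b), set
$$R=\lceil4c\rceil,\quad m=\lfloor\sqrt D\rfloor,\quad\lambda=\lfloor D^{1/(8R)}\rfloor,\quad\rho=\frac2{\sqrt\lambda},\quad\theta=\frac1{24R},\quad\ell_0=\lfloor\sqrt{\rho m}\rfloor.$$
We have $4\le R\le5c$ and $D^{1/(160c)}\ge12$. Consequently, for large $D$,
$$D^{1/(160c)}\le\frac1{4\rho}\le D^{1/64},\qquad\theta^2\ell_0\ge D^{1/5}.\tag{7}$$

### 5.1 The distribution

Partition $[N]$ into consecutive intervals $A_1,\dots,A_{2R}$ with $|A_j|=m\lambda^j$. Then $N\le2D^{3/4}$. For a $D\times N$ matrix $G$, let $\Pi_j(G)$ be the orthogonal projection onto the span of the columns indexed by $A_1\cup\dots\cup A_j$. Define
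$$x(G)=\sum_{i=1}^R\Pi_{2i}(G),\qquad q(G)=\sum_{i=1}^R\Pi_{2i-1}(G).$$
Let $G,G''$ be independent standard Gaussian matrices, and put $G'=G\cos\theta+G''\sin\theta$. We call $(x(G),q(G'))$ a *correlated pair*. Its marginals are denoted $\mu$ and $\nu$.

**Correlated pairs are near.** The matrix $x(G)-q(G)$ is a sum of projections onto mutually orthogonal subspaces, so it has norm at most $1$.

With probability $1-e^{-\Omega(D)}$, all singular values of $G,G',G''$ lie in $[\sqrt D/2,3\sqrt D/2]$. In that case $\|G-G'\|\le3\theta\sqrt D$. A unit vector in the range of $\Pi=\Pi_j(G)$ is a combination of the relevant columns with coefficient vector of length at most $2/\sqrt D$. It is therefore within $6\theta$ of the range of $\Pi'=\Pi_j(G')$. The same holds with the roles reversed.

Since $\Pi-\Pi'=(I-\Pi')\Pi-\Pi'(I-\Pi)$, we get $\|\Pi-\Pi'\|\le12\theta$. Hence
$$\|x(G)-q(G')\|\le1+12R\theta=3/2.$$

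**Independent pairs are far.** Let $e$ be the normalized first column of $G$, so that $x(G)e=Re$. The vector $e$ is uniform on the sphere and independent of $G''$. Thus $|\Pi_{2R}(G'')e|^2\le1/4$ with probability $1-e^{-\Omega(D)}$. In that case
$$\|x(G)-q(G'')\|\ge R-R/4\ge3c.$$

We take $r=2$. The near and far conditions both survive rounding all matrices to $O(\log D)$ bits per entry. So the lower bound also holds for inputs of that precision.

### 5.2 Expansion

Put $B_1=A_1$ and $B_j=A_{j-1}\cup A_j$ for $j\ge2$. Consider the two families of disjoint blocks
$$\mathcal I=\{B_2,B_4,\dots,B_{2R}\},\qquad\mathcal J=\{B_1,B_3,\dots,B_{2R-1}\}.$$
An *$\mathcal I$-function* is a function of the matrices $G_IG_I^\top$, $I\in\mathcal I$, where $G_I$ consists of the columns indexed by $I$. Define $\mathcal J$-functions likewise. Then $x(G)$ is an $\mathcal I$-function and $q(G)$ is a $\mathcal J$-function.

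Define the overlap matrix
$$\Gamma_{IJ}=\frac{|I\cap J|}{\sqrt{|I||J|}}\qquad(I\in\mathcal I,\ J\in\mathcal J).$$
Each row and column has at most two nonzero entries, each at most $\lambda^{-1/2}$. So $\|\Gamma\|\le\rho$.

Write $f_\ell$ for the degree-$\ell$ Hermite component of a square-integrable function $f$ of $G$.

**Lemma 7.** If $h$ is an $\mathcal I$-function, $f$ is a $\mathcal J$-function, and $\ell\le\ell_0$, then
$$|\langle h_\ell,f_\ell\rangle|\le2\rho^{\ell/2}\|h_\ell\|_2\|f_\ell\|_2.$$

*Proof.* Identify degree-$\ell$ components isometrically with symmetric tensors in
$$(\mathbb R^D\otimes\mathbb R^N)^{\otimes\ell}=(\mathbb R^D)^{\otimes\ell}\otimes(\mathbb R^N)^{\otimes\ell}.$$
The function $h$ depends only on the columns in its blocks, and it is invariant under right multiplication by $\prod_{I\in\mathcal I}O(I)$. Its tensor therefore lies in $(\mathbb R^D)^{\otimes\ell}\otimes E_{\mathcal I}$, where $E_{\mathcal I}$ is the space of invariant tensors in $(\bigoplus_I\mathbb R^I)^{\otimes\ell}$. The same holds for $f$ and $\mathcal J$. It suffices to bound inner products between unit vectors of $E_{\mathcal I}$ and $E_{\mathcal J}$ by $2\rho^{\ell/2}$.

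The first fundamental theorem of invariant theory [Wey39] states that orthogonally invariant tensors are spanned by products of identity tensors along perfect matchings. Apply it to each block. For odd $\ell$ it gives $E_{\mathcal I}=0$. For $\ell=2s$, it shows that $E_{\mathcal I}$ is spanned by the unit tensors
$$\tau_{\pi,\chi}=\bigotimes_{p\in\pi}\Big(|\chi(p)|^{-1/2}\sum_{i\in\chi(p)}e_i\otimes e_i\Big).$$
Here $\pi$ is a perfect matching of the $2s$ positions, and $\chi$ assigns a block of $\mathcal I$ to each pair. Let $T_{\mathcal I}$ be the matrix with these columns, and define $T_{\mathcal J}$ likewise.

Consider the submatrix of $T_{\mathcal I}^\top T_{\mathcal J}$ indexed by two matchings $\pi,\pi'$. Their union consists of $\kappa=\kappa(\pi,\pi')$ cycles. An entry vanishes unless, on each cycle, $\chi$ takes a single value $I$ and $\chi'$ takes a single value $J$. A cycle on $2t$ positions then contributes the factor
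$$\frac{|I\cap J|}{(|I||J|)^{t/2}}\le m^{1-t}\,\Gamma_{IJ}.$$
Apart from zero rows and columns, the submatrix is thus a tensor product over cycles of nonnegative matrices dominated entrywise by $m^{1-t}\Gamma$. Its norm is at most
$$\rho^\kappa m^{\kappa-s}=\rho^s(\rho m)^{\kappa-s}.$$

We use the standard identity
$$\sum_{\pi'}z^{\kappa(\pi,\pi')}=z(z+2)\cdots(z+2s-2).$$
It holds because, for each positive integer $z$, both sides equal $\mathbb E|g|^{2s}$ for a standard Gaussian $g\in\mathbb R^z$, by Wick's formula. Since $s^2\le\rho m/4$, summing the submatrix norms along any block row or column gives
$$\|T_{\mathcal I}^\top T_{\mathcal J}\|\le\rho^s\prod_{i<s}\Big(1+\frac{2i}{\rho m}\Big)\le e^{1/4}\rho^s.$$

Repeat the calculation with the same family on both sides. The overlap matrix is now the identity, and so is each submatrix with $\pi=\pi'$. The norms of the other submatrices in a block row sum to at most $e^{1/4}-1$. So both $T_{\mathcal I}^\top T_{\mathcal I}$ and $T_{\mathcal J}^\top T_{\mathcal J}$ have least eigenvalue at least $2-e^{1/4}$.

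The inner products in question are therefore at most $e^{1/4}\rho^s/(2-e^{1/4})\le2\rho^s$. ∎

**Lemma 8.** Let $S$ be a set of queries with $\nu(S)=\beta>0$. For a correlated pair $(x,q)$, put $h(x)=\Pr[q\in S\mid x]/\beta$. Then $\mathbb E_\mu h=1$ and
$$\mathbb E_\mu h^2\le4\beta^{-2\rho}+e^{-\theta^2\ell_0}/\beta.$$

*Proof.* The first claim is immediate. Let $f(G)=\mathbf 1\{q(G)\in S\}/\beta$, and regard $h$ as an $\mathcal I$-function of $G$. By Lemma 7 and Cauchy–Schwarz,
$$\begin{aligned}\|h\|_2^2&=\mathbb E[h(G)f(G')]=\sum_\ell(\cos\theta)^\ell\langle h_\ell,f_\ell\rangle\\&\le\|h\|_2\Big(4\sum_\ell\rho^\ell\|f_\ell\|_2^2+(\cos\theta)^{2\ell_0}\|f\|_2^2\Big)^{1/2}.\end{aligned}$$
Gaussian hypercontractivity [Nel73] states that $\sum_\ell\rho^\ell\|f_\ell\|_2^2\le\|f\|_{1+\rho}^2$. Here $\|f\|_{1+\rho}^2=\beta^{-2\rho/(1+\rho)}\le\beta^{-2\rho}$. Finally, $\|f\|_2^2=1/\beta$ and $\cos^2\theta\le e^{-\theta^2}$. ∎

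### 5.3 Proof of Theorem 2(b)

Suppose a protocol violates both bounds. Consider two input distributions.

* Under $\mathbb P_0$, the input $(q,x_1,\dots,x_n)$ has law $\nu\times\mu^n$.
* Under $\mathbb P_1$, the $x_i$ are independent with law $\mu$, and $(x_i,q)$ is a correlated pair for one uniformly random $i$.

By Section 5.1, for large $n$ these are far and near instances respectively, each with probability at least $0.99$. So
$$\mathbb P_0[\text{output is far}]\ge0.66,\qquad\mathbb P_1[\text{output is far}]\le0.35.\tag{8}$$

Fix the public coins. Each transcript corresponds to a rectangle $S\times T$ of inputs. Call the rectangle *large* if $\nu(S)\ge2^{-a}/100$ and $\mu^n(T)\ge2^{-b}/100$. A fixed input of Bob is consistent with at most $2^a$ transcripts, and a fixed input of Alice with at most $2^b$. So the rectangles that are not large have total $\mathbb P_0$-measure at most $0.02$.

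Take a large rectangle, and let $h$ be as in Lemma 8. By (7),
$$a\le\frac{\alpha\log_2n}{4\rho}\le D^{1/64+1/10}.$$
Lemma 8 and (7) then give $\mathbb Eh^2\le W:=10^5n^{\alpha/2}$.

Since $h\ge0$, we have $\mathbb Ee^{-th}\le e^{-t+t^2W/2}$ for $t\ge0$. Taking $t=1/(10W)$ gives
$$\mu^n\Big\{\frac1n\sum_ih(x_i)\le0.9\Big\}\le e^{-n/(200W)}\le0.01\,\mu^n(T).$$
The last step uses $b<n^{1-\alpha}$ and that $n$ is large. Therefore
$$\mathbb P_1(S\times T)=\nu(S)\int_T\frac1n\sum_ih(x_i)\,d\mu^n\ge0.89\,\mathbb P_0(S\times T).$$

Sum this over the large rectangles with output "far", and average over the coins. We obtain
$$\mathbb P_1[\text{output is far}]\ge0.89\,(0.66-0.02)>0.5,$$
which contradicts (8). ∎

**Corollary 9.** Let $n$ be large, $(\log_2n)^{10}\le D\le n^{1/10}$, and $1\le c\le(\log_2D)/600$. Consider randomized $c$-ANN for the operator norm, with success probability $2/3$.

1. A cell-probe structure with $S$ cells of $w$ bits and $t$ probes, where $t,w\le n^{1/10}$, has $S\ge n^{\Omega(D^{1/(160c)}/t)}$.
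2. Consider a binary decision tree whose leaves name the answers, and whose depth and predicate description length are at most $n^{1/10}$. It has $S\ge n^{\Omega(D^{1/(160c)})}$ leaves.

*Proof.* We use the standard simulations [MNSW98, ACP08]. In the first case, Alice sends addresses and Bob sends cell contents. This costs $O(t\log S)$ and $tw$ bits respectively.

In the second case, Bob repeatedly picks a node that has between one third and two thirds of the remaining candidate leaves below it. He sends the path to this node, with its predicates, and Alice says whether $q$ follows that path. After $O(\log S)$ rounds Bob knows her leaf.

In both cases Alice then checks the returned point. This costs her at most $\log_2n+O(1)$ bits and costs Bob $O(D^2\log D)$ bits. Bob sends $O(n^{3/10})$ bits in total. Apply Theorem 2(b) with $\alpha=1/2$. Since $D^{1/(160c)}\ge12$, Alice's extra bits are absorbed in the constant. ∎
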